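\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Ktop}{K_{\mathrm{top}}}

\title{Universal cycles on hyper-K\"ahler varieties of Kummer type}
\author{Claude}
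\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The intermediate Jacobian $J$ of a hyper-K\"ahler variety $X$ of generalized Kummer type is an abelian fourfold. By a theorem of Markman, each of its points is the Abel-Jacobi invariant of a cycle of codimension two.

We show that these cycles do not in general fit into a universal cycle on $J\times X$. Our examples form locally complete families in dimension $2n$ whenever $n+1$ is not a prime, the square of a prime, or a product of twin primes. The least multiple of the identity of $J$ that is induced by a cycle is unbounded as $n$ varies.

More strongly, the integral coniveau and strong coniveau filtrations on $H^3(X;\Z)$ differ. The proof compares the Hodge structure of $X$ with its topological $K$-theory.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
All varieties are defined over $\mathbb C$, and cohomology means singular cohomology.

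\subsection{A question of Voisin}
Let $X$ be a smooth projective variety with $h^{3,0}(X)=0$. Its intermediate Jacobian $J=J^3(X)$ is an abelian variety with $H_1(J;\Z)=H^3(X;\Z)/\mathrm{tors}$. A cycle $Z\in\CH^2(J\times X)$ defines an endomorphism of $J$, which sends $t$ to the Abel-Jacobi invariant of $Z_t-Z_0$. One calls $Z$ a \emph{universal cycle} if this endomorphism is the identity.

Voisin \cite{voisinAJ} raised the question of the existence of universal cycles for varieties with trivial $\CH_0$, where it is a necessary condition for stable rationality. She later found unirational threefolds without one \cite{voisinuniv}.

The question makes sense as soon as the Abel-Jacobi map is surjective. This is the case for projective hyper-K\"ahler varieties of $\mathrm{Kum}_n$-type, that is, projective deformations of a generalized Kummer variety of dimension $2n\ge4$. Their intermediate Jacobians are abelian fourfolds of Weil type \cite{ogrady}, and Markman \cite{markman} proved that the Abel-Jacobi map is onto.

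\begin{question}\label{question}
Does every projective hyper-K\"ahler variety of $\mathrm{Kum}_n$-type have a universal cycle?
\end{question}

Markman's theorem implies that some cycle on $J\times X$ induces multiplication by a positive integer. We write $\ind(X)$ for the least such integer, so the question is whether $\ind(X)=1$. We are not aware of any previous lower bound for this number.

\subsection{Lower bounds for the index}
We answer Question \ref{question} negatively. For each $d\ge1$, we consider a four-dimensional, locally complete family $\mathcal M_{n,d}$ of polarized varieties of $\mathrm{Kum}_n$-type, specified in \S\ref{ss:levelone}. The polarization has Beauville-Bogomolov-Fujiki square $2d$ and divisibility $1$.

\begin{definition}
A divisor $j\ge2$ of $n+1$ is \emph{admissible} if either $j=2$ and $n\ge5$, or $n+1\ge j^2+2j+4$.
\end{definition}

\begin{theorem}\label{intro:index}
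Suppose $X$ is a very general member of $\mathcal M_{n,d}$. Then $\ind(X)$ is a multiple of every admissible divisor of $n+1$.
\end{theorem}

In particular, the index is unbounded as $n$ varies. Taking for $j$ the least prime factor of $n+1$ gives:

\begin{corollary}\label{intro:nouniv}
Suppose $n+1$ is not a prime, the square of a prime, or a product of twin primes; for instance, suppose $n\ge5$ is odd. Then a very general member $X$ of $\mathcal M_{n,d}$ has no universal cycle, and the integral Hodge conjecture fails in degree $4$ on $J\times X$.
\end{corollary}

These are proved in \S\ref{ss:conclusion}. The generalized Kummer varieties themselves do have universal cycles (Proposition \ref{kummeruniv}), so this property is not invariant under deformation.

\begin{remark}
We do not decide Question \ref{question} in the remaining dimensions, which include $2n=4,6,8$. Nor do we compute the exact value of $\ind(X)$.
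\end{remark}

\subsection{Strong coniveau}
The failure already occurs for individual cohomology classes. Write $N^1H^3(X;\Z)$ for the classes that vanish outside a divisor, and $\tilde N^1H^3(X;\Z)$ for the subgroup generated by Gysin images from smooth projective varieties of smaller dimension. These groups agree rationally. Benoist and Ottem \cite{benoistottem} showed that they can differ integrally.

\begin{theorem}\label{intro:coniveau}
Suppose $X$ is a very general member of $\mathcal M_{n,d}$ and $j$ is an admissible divisor of $n+1$. Then $N^1H^3(X;\Z)=H^3(X;\Z)$, and there is a surjection
\[N^1H^3(X;\Z)/\tilde N^1H^3(X;\Z)\to\Z/j\Z.\]
\end{theorem}

Let us outline the argument. A class in $\tilde N^1H^3$ is the leading term of the Chern character of an element of $\Ktop^1(X)$, all of whose terms lie in Hodge substructures of level one (\S\ref{ss:obstruction}). So we need to locate these substructures relative to the lattice $\Ktop^1(X)$.

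The low degree cohomology of a generalized Kummer variety is generated by the K\"unneth components of the Chern character of the universal ideal sheaf. To be compatible with the Hodge structure of a general deformation, this Chern character has to be multiplied by
\[\exp\left(\frac{\delta}{2(n+1)}\right),\]
where $2\delta$ is the class of the Hilbert-Chow divisor. We use this in \S\ref{ss:levelone} to describe the classes of level one. In \S\ref{s:tests} we restrict them to explicit families of points on a product of elliptic curves. The denominator above then produces a congruence modulo $n+1$.

\subsection{Related work}
The rational theory of cycles on these varieties is well developed. The Kuga-Satake correspondence is algebraic by Voisin \cite{voisinfoot}, who builds on \cite{ogrady,markman}. The rational Hodge conjecture for varieties of Kummer type is the subject of the recent preprints of Floccari-Fu \cite{floccarifu} for even $n$ and Wen-Wen \cite{wenwen} for odd $n$.

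Topological obstructions to algebraicity go back to Atiyah and Hirzebruch \cite{AHcycles}. Benoist and Ottem \cite{benoistottem} obstruct strong coniveau using Steenrod operations and complex cobordism, and our Proposition \ref{obstruction} is a Hodge-theoretic variant of their method. The idea of combining such obstructions with Hodge theory is not new: see Benoist \cite{benoist} for Steenrod operations, and Perry \cite{perry} and Hotchkiss \cite{hotchkiss} for topological $K$-theory. Hotchkiss also exploits the denominators in the exponential of a rational class of degree two. The normalization of the Chern character and its equivariance are due to Markman \cite{markmanBB,markman}. In the positive direction, Voisin \cite{voisinconiveau} proved that the two coniveau filtrations on $H^3$ agree modulo torsion for rationally connected threefolds.

\section{Strong coniveau and topological \texorpdfstring{$K$}{K}-theory}
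\subsection{Recollections on coniveau}
In this section $X$ is any smooth projective variety. The group $\tilde N^1H^3(X;\Z)$ is generated by the classes $f_\ast u$, where $f:D\to X$ is a morphism from a smooth projective variety of dimension $\dim X-1$ and $u\in H^1(D;\Z)$. It is contained in $N^1H^3(X;\Z)$.

\begin{theorem}[{\cite[Th\'eor\`eme 3.1]{CTV}}]\label{torsionfree}
The group $H^3(X;\Z)/N^1H^3(X;\Z)$ is torsion-free.
\end{theorem}

Indeed, this group embeds in the global sections of the Zariski sheaf $\mathcal H^3(\Z)$, and the cited theorem says that this sheaf is torsion-free.

\begin{lemma}\label{cylinder}
Suppose $B$ is smooth and projective and $Z\in\CH^2(B\times X)$. Then the image of $Z_\ast:H_1(B;\Z)\to H^3(X;\Z)$ lies in $\tilde N^1H^3(X;\Z)$.
\end{lemma}
\begin{proof}
By the Lefschetz hyperplane theorem, we may restrict $Z$ and assume that $B$ is a curve. By linearity, we may also assume that $Z$ is a subvariety. A resolution $D$ of $Z$ has dimension $\dim X-1$, and $Z_\ast$ is the composition $H_1(B;\Z)\cong H^1(B;\Z)\to H^1(D;\Z)\to H^3(X;\Z)$.
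\end{proof}

\subsection{The obstruction}\label{ss:obstruction}
\begin{definition}
Denote by $L^{2i+1}(X)\subset H^{2i+1}(X;\Q)$ the largest Hodge substructure whose only Hodge types are $(i+1,i)$ and $(i,i+1)$. We say that its elements have \emph{level one}.
\end{definition}

\begin{proposition}\label{obstruction}
For every $x\in\tilde N^1H^3(X;\Z)$ there is a class $\xi\in\Ktop^1(X)$ with
\[\ch(\xi)=\xi_1+\xi_2+\cdots,\qquad\xi_i\in L^{2i+1}(X),\]
such that $\xi_1$ is the image of $x$ in $H^3(X;\Q)$.
\end{proposition}
\begin{proof}
It is enough to treat $x=f_\ast u$ as above. Represent $u$ by a map $D\to S^1$. Pulling back a generator of $\Ktop^1(S^1)$ gives a class $\hat u\in\Ktop^1(D)$ with $\ch(\hat u)=u$. Put $\xi=f_!\hat u$. The differentiable Riemann-Roch theorem \cite{AHRR} gives
\[\ch(\xi)=f_\ast\bigl(u\cdot\td(D)\bigr)\cdot\td(X)^{-1}.\]
Todd classes are Hodge classes, so the component of degree $2i+1$ is the image of $u$ under a morphism of Hodge structures $H^1(D;\Q)(-i)\to H^{2i+1}(X;\Q)$. The lowest component is $f_\ast u$.
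\end{proof}

\section{Cohomology of generalized Kummer varieties}
\subsection{Recollections on tautological classes}\label{ss:taut}
From now on we put $m=n+1$ and assume $m\ge6$. Let $A$ be an abelian surface, and let $K\subset A^{[m]}$ be the fiber over $0$ of the summation map. Fix a basis $e_1,\dots,e_4$ of $H^1(A;\Z)$ with $e_1e_2e_3e_4=\pt$, and write
\[S=H^1(A;\Q)\oplus H^3(A;\Q).\]

Let $\mathcal Z\subset A\times K$ be the universal subscheme and $\pi:A\times K\to K$ the projection. For $a\in H^\ast(A;\Q)$, set
\[G(a)=\pi_\ast\bigl(\ch(\mathcal O_{\mathcal Z})\cdot a\bigr),\qquad I(a)=\pi_\ast\bigl(\ch(\mathcal I_{\mathcal Z})\cdot a\bigr)=\int_Aa-G(a).\]
We write $G_k(a)$ for the component of $G(a)$ in $H^k(K;\Q)$, and abbreviate
\[\delta=-G_2(1),\qquad\mu(\alpha)=G_2(\alpha),\qquad x(s)=G_3(s)\]
for $\alpha\in H^2(A;\Q)$ and $s\in S$. Then $H^2(K;\Z)=\mu(H^2(A;\Z))\oplus\Z\delta$. This sum is orthogonal for the Beauville-Bogomolov-Fujiki form $q$, the map $\mu$ is an isometry onto its image, and $q(\delta)=-2m$.

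\begin{theorem}[\cite{LQW}, \cite{GS}]\label{generation}
The subring $R\subset H^\ast(K;\Q)$ generated by the classes $G_k(a)$ is the ring of invariants under translation by $A[m]$. It contains $H^k(K;\Q)$ for every $k<m$.
\end{theorem}

Let us explain how this follows from the references. The corresponding classes generate $H^\ast(A^{[m]};\Q)$ by \cite{LQW}. Since $A^{[m]}=(A\times K)/A[m]$, their restrictions generate the invariants. In the decomposition of $H^\ast(K;\Q)$ by partitions of $m$ given in \cite{GS}, non-invariant classes only come from partitions whose parts have a common factor. Such a partition has $l\le m/2$ parts, and contributes in degrees at least $2(m-l)\ge m$.

\subsection{The action of the spin group}
For $\alpha\in H^2(A;\Q)$, let $\iota_\alpha$ be the operator on $H^\ast(A;\Q)=\bigwedge^\ast H^1(A;\Q)$ given by contraction with the bivector $\beta\mapsto(\alpha,\beta)=\int_A\alpha\beta$. Thus $\iota_\alpha(\pt)=\alpha$. For $u\in H^1(A;\Q)$ and $w\in H^3(A;\Q)$ we have
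\begin{equation}\label{clifford}
\iota_\alpha(\beta u)+\iota_\beta(\alpha u)=(\alpha,\beta)u,\qquad\alpha\,\iota_\beta w+\beta\,\iota_\alpha w=(\alpha,\beta)w.
\end{equation}

The spin group of $H^1(A;\Q)\oplus H_1(A;\Q)$ acts on $H^\ast(A;\Q)$. Let $\mathbf G$ be the stabilizer of the Mukai vector $v=1-m\,\pt$. Its Lie algebra $\mathfrak g$ is spanned by $\mathfrak{sl}(H^1(A;\Q))$ and the operators
\[D_\alpha=\alpha\wedge(-)+\tfrac1m\iota_\alpha.\]
We have $\mathfrak g_\R\cong\mathfrak{so}(3,4)$, and $S$ is the spin representation of $\mathfrak g$.

\begin{theorem}[\cite{markman}]\label{equivariance}
For every $g$ in a Zariski dense subgroup of $\mathbf G(\Q)$, there are a graded ring automorphism $\gamma_g$ of $R$ and a class $c_g\in H^2(K;\Q)$ such that
\[\gamma_g(I(a))=I(ga)\exp(c_g)\qquad\text{for all }a\in H^\ast(A;\Q).\]
\end{theorem}
\begin{remark}
Markman works on $M=A^{[m]}\times\operatorname{Pic}^0(A)$ with its universal sheaf $\mathcal E$. For $g$ in the integral spin group fixing $v$, he constructs a monodromy operator $\gamma_g$ of $M$ such that $g\otimes\gamma_g$ multiplies $\ch(\mathcal E)$ by the exponential of a class in $H^2(M;\Q)$. This operator descends to $R$, which is the quotient of $H^\ast(M;\Q)$ by the ideal generated by $H^1(M;\Q)$. To get the statement above, replace $g$ by its inverse transpose for the Poincar\'e pairing. This preserves $\mathbf G$, as each $D_\alpha$ is self-adjoint and the elements of $\mathfrak{sl}(H^1(A;\Q))$ are skew-adjoint.
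\end{remark}

To remove the factor $\exp(c_g)$, put
\[\lambda=\frac{\delta}{2m},\qquad\kappa(a)=I(a)\exp(\lambda).\]
Since $I(v)=-2m+\delta+\cdots$, the class $\lambda$ is characterized by the vanishing of the degree two component $\kappa_2(v)$. As $gv=v$, this forces $c_g+\gamma_g(\lambda)=\lambda$, and therefore $\gamma_g(\kappa(a))=\kappa(ga)$.

Let $\mathcal R$ be the free graded-commutative algebra on the following representations of $\mathbf G$: a copy of $H^{\rm ev}(A;\Q)/\Q v$ in degree $2$, a copy of $H^{\rm ev}(A;\Q)$ in each even degree at least $4$, and a copy $S_i$ of $S$ in degree $2i+1$ for each $i\ge1$. The components of $-\kappa$ define a surjection $\mathcal R\to R$, which is an isomorphism in degree $2$. By Zariski density, its kernel is stable under $\mathbf G$. So $\mathfrak g$ acts on $R$ by derivations, and $\kappa$ is equivariant.

We write $y_i(s)\in S_i$ for the generator given by $s\in S$, and also for its image in $R$. This image is the component of degree $2i+1$ of $G(s)\exp(\lambda)$. For example,
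\begin{equation}\label{y2}
y_1(s)=x(s),\qquad y_2(s)=G_5(s)+\lambda x(s).
\end{equation}
In degree two we have $\kappa_2(1)=m\lambda$, $\kappa_2(\beta)=-\mu(\beta)$ and $\kappa_2(\pt)=\lambda$. Hence
\begin{equation}\label{degreetwo}
D_\alpha\lambda=-\tfrac1m\mu(\alpha),\qquad D_\alpha\mu(\beta)=-2(\alpha,\beta)\lambda.
\end{equation}
This action identifies $\mathfrak g$ with $\mathfrak{so}(H^2(K;\Q),q)$.

There is a second action of the same Lie algebra on $H^\ast(K;\Q)$.

\begin{theorem}[\cite{verbitsky}, \cite{LL}; see also {\cite[\S2]{GKLR}}]\label{LLV}
The Lie algebra generated by the Lefschetz operators of $K$ and their duals contains a copy of $\mathfrak{so}(H^2(K;\Q),q)$. It acts by degree-preserving derivations, extending the standard action on $H^2(K;\Q)$. For every hyper-K\"ahler deformation $X$ of $K$, its real span contains the operator $W$ which is $\sqrt{-1}(a-b)$ on $H^{a,b}(X)$.
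\end{theorem}

This action preserves $R$, since $A[m]$ acts trivially on $H^2(K;\Q)$.

\begin{lemma}\label{twoactions}
The two actions of $\mathfrak g$ on $R$ coincide.
\end{lemma}
\begin{proof}
For $D\in\mathfrak g$, let $z(D)$ be the difference of the two operators on $R$. It is a degree-preserving derivation that kills $H^2(K;\Q)$. So it commutes with the Lefschetz operators, hence with their duals, and hence with the Lie algebra in Theorem \ref{LLV}. In particular $z$ is a homomorphism of Lie algebras.

The top cohomology is spanned by products of classes of degree two, so $z(D)$ kills it and is skew for the Poincar\'e pairing. It also commutes with $W$ and with the $\mathfrak{sl}_2$-triple of a K\"ahler class. By the Hodge-Riemann relations, it is then skew for a positive definite form on $R_\R$ that does not depend on $D$. As $\mathfrak g_\R$ is simple and noncompact, we get $z=0$.
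\end{proof}

\subsection{Classes of level one}\label{ss:levelone}
Fix $d\ge1$ and put
\[h=\mu(e_1e_3-d\,e_2e_4),\]
so that $q(h)=2d$. Consider marked hyper-K\"ahler deformations $X$ of $K$ with period in $h^\perp$. All such periods occur, the manifolds are projective, and for a very general period one of $\pm h$ is ample \cite{huybrechts}. We take for $\mathcal M_{n,d}$ a component of the moduli space of polarized varieties obtained in this way.

For the rest of the article, $X$ is a very general member of it, so that the Hodge group of $h^\perp$ is $\operatorname{SO}(h^\perp)$. We identify the cohomology and the topological $K$-theory of $X$ with those of $K$ by parallel transport.

Let $(\alpha_k)$ and $(\alpha^k)$ be dual bases of $H^2(A;\Q)$. Define $c:S\to H^2(K;\Q)\otimes S$ by
\begin{equation}\label{defc}
\begin{aligned}
c(u)&=\lambda\otimes u+\sum_k\mu(\alpha^k)\otimes\alpha_ku,&&u\in H^1(A;\Q),\\
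c(w)&=-\lambda\otimes w-\frac1m\sum_k\mu(\alpha^k)\otimes\iota_{\alpha_k}w,&&w\in H^3(A;\Q).
\end{aligned}
\end{equation}

\begin{lemma}
The map $c$ is $\mathfrak g$-equivariant.
\end{lemma}
\begin{proof}
It commutes with $\mathfrak{sl}(H^1(A;\Q))$ by construction. From (\ref{degreetwo}) we get
\begin{align*}
D_\alpha c(u)&=-\tfrac1m\mu(\alpha)\otimes u-\lambda\otimes\alpha u+\tfrac1m\sum_k\mu(\alpha^k)\otimes\iota_\alpha(\alpha_ku),\\
mD_\alpha c(w)&=\mu(\alpha)\otimes w+\lambda\otimes\iota_\alpha w-\sum_k\mu(\alpha^k)\otimes\alpha\,\iota_{\alpha_k}w.
\end{align*}
By (\ref{clifford}), the right hand sides are $c(\alpha u)$ and $c(\iota_\alpha w)$, as required.
\end{proof}

Write $c_i(s)\in H^2(K;\Q)\cdot S_i\subset\mathcal R^{2i+3}$ for the element given by $c(s)$. For $i\ge2$, there is a decomposition of $\mathfrak g$-modules
\[\mathcal R^{2i+1}=S_i\oplus\bigl(H^2(K;\Q)\cdot S_{i-1}\bigr)\oplus\mathcal P^{2i+1},\]
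where $\mathcal P^{2i+1}$ is spanned by all other monomials in the generators. Note that $\mathcal P^5=0$.

\begin{proposition}\label{levelone}
Suppose $5\le2i+1<m$. Then every class in $L^{2i+1}(X)$ is the image of an element
\[y_i(s)+c_{i-1}(s')+h\,y_{i-1}(s'')+p\in\mathcal R^{2i+1}\]
with $s,s',s''\in S$ and $p\in\mathcal P^{2i+1}$.
\end{proposition}
\begin{proof}
Let $\mathfrak h=\mathfrak{so}(h^\perp)\subset\mathfrak g$, a form of $\mathfrak{so}_6$. The stabilizer of $L^{2i+1}(X)$ in $\mathfrak h$ is an algebraic Lie subalgebra defined over $\Q$, and its real span contains $W$. By the choice of $X$ it is all of $\mathfrak h$. The eigenvalues of $W$ on $L^{2i+1}(X)$ are $\pm\sqrt{-1}$. So in standard coordinates every weight of this module has first coordinate $\pm\frac12$, and by Weyl symmetry all its coordinates are $\pm\frac12$. Thus $L^{2i+1}(X)_{\mathbb C}$ is a sum of half-spin representations $S^\pm$.

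By Theorem \ref{generation} and Lemma \ref{twoactions}, the map $\mathcal R^{2i+1}\to H^{2i+1}(X;\Q)$ is a surjection of $\mathfrak h$-modules. By complete reducibility, our class lifts to the sum of the half-spin submodules of $\mathcal R^{2i+1}$, which is defined over $\Q$.

It remains to find the half-spin part of $H^2(K;\Q)\otimes S$. We have $S_{\mathbb C}=S^+\oplus S^-$, and $h^\perp_{\mathbb C}\otimes S^\pm$ is the sum of $S^\mp$ and an irreducible representation of dimension $20$. So the half-spin part has dimension $16$. It contains $c(S)$ and $h\otimes S$. Looking at the coefficient of $\lambda$ shows that $c$ is injective and that these subspaces meet trivially, so they span it.
\end{proof}

\section{Test families}\label{s:tests}
\subsection{Configurations}\label{ss:config}
We will restrict classes along continuous maps $\Sigma\to K$ of the following kind. Choose coordinates $t_1,\dots,t_4\in\R/\Z$ on $A$ with $e_i=[dt_i]$. A \emph{cluster} is an algebraic family of finite subschemes of $A$ over a projective variety $Y$, translated by an affine map $p:T\to A$ from a real torus. Its classes $G(a)\in H^\ast(T\times Y;\Q)$ are found by substituting $e_i+p^\ast e_i$ for $e_i$ in $a$, and then using the family over $Y$. A single moving point is a cluster with $G(a)=p^\ast a$.

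Suppose we have clusters over a common space $\Sigma$, of total length at most $m$, such that each is supported in a level set of $t_4$ and the sum of all their points is constant. Move them to distinct level sets, and add stationary points at further levels to reach length $m$. After one constant translation the sum is zero, so we get a map $\Sigma\to K$. We call it a \emph{configuration}. The clusters are disjoint, so the pullback of $G(a)$ is the sum of their contributions. It vanishes if $a$ is a monomial involving $e_4$.

We omit the coordinate $t_4$ when listing points. By a \emph{double point} we mean the family over $\PP^1$ of all subschemes of length two with a given support. On this $\PP^1$ the class $\delta$ has degree $-1$, and $G(1)=2-\delta$.

Put $w_0=e_1e_2e_3$. Let $w_0^\ast,e_3^\ast:S\to\Q$ be the coefficients of $w_0$ and $e_3$ in the monomial basis. The three points
\begin{equation}\label{threepoints}
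(t_1,t_2,t_3),\qquad(-t_1,0,0),\qquad(0,-t_2,-t_3)
\end{equation}
form a configuration over $T^3=(\R/\Z)^3$. Integrating over it gives a homomorphism
\[\theta:H^3(K;\Z)\to\Z,\qquad\theta(x(s))=w_0^\ast(s).\]
It is surjective, because $x(w_0)=\pi_\ast([\mathcal Z]\cdot w_0)$ is an integral class.

\begin{proposition}\label{kummeruniv}
The generalized Kummer variety $K$ has a universal cycle.
\end{proposition}
\begin{proof}
Let $\hat A=\operatorname{Pic}^0(A)$, and let $\mathcal V$ be the vector bundle on $\hat A\times K$ obtained by pushing forward the Poincar\'e bundle from $\hat A\times\mathcal Z$. Since $H^1(K;\Q)=0$, the components of $c_2(\mathcal V)$ and $-\ch_2(\mathcal V)$ in $H^1(\hat A)\otimes H^3(K)$ agree. So the cycle $[\mathcal Z]+c_2(\mathcal V)$ on $A\times\hat A\times K$ maps $H_1(A\times\hat A;\Z)$ onto the lattice $x(H^{\rm odd}(A;\Z))\subset H^3(K;\Z)/\mathrm{tors}$. This lattice has finite index by Theorem \ref{generation}.

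Consider the configuration (\ref{threepoints}), and the configuration over $S^1\times\PP^1$ formed by a double point at $(t,0,0)$ and the point $(-2t,0,0)$. Permuting the four coordinates gives eight integral $3$-cycles which, up to sign, are dual to the classes $x(s)$ for monomials $s$. Hence $H_1(A\times\hat A;\Z)\to H^3(K;\Z)/\mathrm{tors}$ is bijective. The Abel-Jacobi map $A\times\hat A\to J^3(K)$ is then an isomorphism, and transporting our cycle along it gives a universal cycle.
\end{proof}

The deformation class of $K$ does not depend on $A$. From now on we take $A=E\times E'$, a product of elliptic curves, with $e_1,e_2$ an oriented basis of $H^1(E;\Z)$ and $e_3,e_4$ one of $H^1(E';\Z)$.

\subsection{Divisibility by two}
\begin{proposition}\label{two}
Suppose $m\ge6$ is even. Then $\theta(x)$ is even for every $x\in\tilde N^1H^3(X;\Z)$.
\end{proposition}
\begin{proof}
We construct an integral $5$-cycle that annihilates $L^5(X)$. By Proposition \ref{levelone}, it suffices to annihilate $y_2(s)$, $c_1(s)$ and $h\,x(s)$ for all monomials $s$. Consider the classes
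\[P_0=\delta\,x(w_0),\quad P_1=\mu(e_2e_3)x(e_1),\quad P_2=\mu(e_3e_1)x(e_2),\quad P_3=\mu(e_1e_2)x(e_3).\]
By (\ref{y2}) and (\ref{defc}),
\begin{equation}\label{weightw0}
y_2(w_0)=G_5(w_0)+\frac{P_0}{2m},\qquad c_1(w_0)=-\frac{P_0}{2m}-\frac{P_1+P_2+P_3}{m}.
\end{equation}
On any configuration we also have $h\,x(e_2)=-P_2$.

We begin with four configurations over $T^3\times\PP^1$. The first, $\Sigma_0$, consists of a stationary double point and the points (\ref{threepoints}). The configuration $\Sigma_3$ consists of a double point at $(0,0,t_3)$ and the points
\[(t_1,t_2,0),\qquad(-t_1,0,-2t_3),\qquad(0,-t_2,0).\]
We obtain $\Sigma_1$ and $\Sigma_2$ from it by permuting the three coordinates cyclically.

For $I\subset\{1,2,3\}$, the pullback of $G(e_I)$ to any of these is a linear combination of $dt_I$ and $dt_I\,\delta$. The second term occurs only if the double point moves in every direction of $I$. So among the classes $G_5(s)$, $\delta\,x(s)$ and $\mu(\alpha)x(s)$, with $s$ and $\alpha$ monomials, only $G_5(w_0)$ and $\pm P_0,\dots,\pm P_3$ can have nonzero integral. With suitable orientations,
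\[\int_{\Sigma_k}G_5(w_0)=0,\qquad\int_{\Sigma_k}P_l=\begin{cases}1&k=l,\\0&k\ne l.\end{cases}\]

Next let $\Sigma=S^1\times\operatorname{Sym}^2E$. Over $(t,p_1+p_2)$, take the divisor $p_1+p_2$ on the copy of $E$ at $t_3=t$, together with the point $-p_1-p_2$ on the copy at $t_3=-2t$. Write $\tau=[dt]$. Let $\eta$ be the class of the curve $0+E\subset\operatorname{Sym}^2E$, let $\epsilon_1,\epsilon_2$ be the pullbacks of $e_1,e_2$ under the sum map, and put $f=\epsilon_1\epsilon_2$. By \cite{macdonald},
\[\eta^2=\eta f=1,\qquad f^2=0,\qquad c_1(\operatorname{Sym}^2E)=2\eta-f.\]
The universal divisor $\mathcal D\subset E\times\operatorname{Sym}^2E$ has class $2e_1e_2+\gamma+\eta$, where the mixed K\"unneth component $\gamma$ satisfies $\gamma^2=-2e_1e_2f$. Expanding $\ch(\mathcal O_{\mathcal D})=1-\exp(-\mathcal D)$ shows that, before translation, this family has
\[G(1)=2-(2\eta-f),\qquad G(e_i)=\epsilon_i(1-\eta),\qquad G(e_1e_2)=\eta-\tfrac12\eta^2\]
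for $i=1,2$. Including the translation and the third point, we find on $\Sigma$:
\begin{gather*}
\delta=2\eta-f,\qquad\mu(e_1e_2)=\eta+f,\qquad\mu(e_ie_3)=3\epsilon_i\tau,\\
x(e_i)=-\eta\epsilon_i,\qquad x(e_3)=-\delta\tau,\qquad x(w_0)=(\eta-2f)\tau,\\
G_5(w_0)=-\tfrac12\eta^2\tau,\qquad G_5(u)=0\quad\text{for }u\in H^1(A;\Q).
\end{gather*}
It follows that
\[\int_\Sigma G_5(w_0)=-\tfrac12,\qquad\int_\Sigma P_l=-3\quad(l=0,1,2,3).\]
Since $\delta^2=0$ on $\Sigma$, we also get $\int_\Sigma\delta\,x(u)=0$ for $u\in H^1(A;\Q)$.

If $s\ne w_0$ is a monomial, then every term of the sums over $k$ in (\ref{defc}), written in the monomial basis, involves $e_4$. So $y_2(s)$ and $c_1(s)$ integrate to zero on all five configurations. The same holds for $h\,x(s)$ if $s\ne e_2$. As $m$ is even, we can form the integral cycle
\[\sigma=[\Sigma]+(m+3)[\Sigma_0]+3[\Sigma_1]+3[\Sigma_2]+\left(3-\tfrac m2\right)[\Sigma_3].\]
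Its values on $G_5(w_0),P_0,P_1,P_2,P_3$ are $-\frac12,m,0,0,-\frac m2$. By (\ref{weightw0}) it annihilates $y_2(w_0)$ and $c_1(w_0)$, and it annihilates $h\,x(e_2)$ as well. Thus $\sigma$ annihilates $L^5(X)$.

Now let $\xi$ be the class attached to $x$ by Proposition \ref{obstruction}. The Chern character is integral on a product of spheres, so $\int_{\Sigma_k}\xi_2\in\Z$. Since $\int_\sigma\xi_2=0$, we get $\int_\Sigma\xi_2\in\Z$. Riemann-Roch for the projection $\Sigma\to S^1$ shows that
\[\int_\Sigma\ch(\xi)\td(\operatorname{Sym}^2E)=\int_\Sigma\xi_2+\frac12\int_\Sigma x\,\delta=\int_\Sigma\xi_2-\frac32\theta(x)\]
is an integer. Hence $\theta(x)$ is even.
\end{proof}

\subsection{Higher divisibility}
For larger divisors we have to deal with the terms in $\mathcal P^{2i+1}$. We remove them by an interpolation, at the cost of using more points.

\begin{proposition}\label{higher}
Suppose $j\ge2$ divides $m$ and $m\ge j^2+2j+4$. Then $j$ divides $\theta(x)$ for every $x\in\tilde N^1H^3(X;\Z)$.
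\end{proposition}

Let $\zeta\in H^2(\PP^j;\Z)$ be minus the hyperplane class and put $z=e^\zeta-1$. The image of the Chern character of $\PP^j$ is
\[\mathcal K=\Z[z]/(z^{j+1})\subset\Q[\zeta]/(\zeta^{j+1}).\]
We use two auxiliary families, each over a real surface $C$ with a generator $\varepsilon$ of $H^2(C;\Z)$:

(i) a stationary double point over $C=\PP^1$, on which $\delta=\varepsilon$ and $\mu=0$;

(ii) the points $(t_1,t_2,0)$, $(-t_1,0,0)$, $(0,-t_2,0)$ over $C=(\R/\Z)^2$, on which $\delta=0$, $\mu(e_1e_2)=\varepsilon$, and $\mu$ kills the other monomials.

In both cases $h$ restricts to zero, and so does $G(s)$ for every $s\in S$.

Put $\Sigma=S^1\times\PP^j\times C$, and let $\tau$ generate $H^1(S^1;\Z)$. Given a linear form $\varphi$ on $S$, define a ring homomorphism $\rho_\varphi:\mathcal R\to H^\ast(\Sigma;\Q)$ as follows. In degree two it is the restriction to $C$ described above. It kills the even generators of higher degree. On odd generators, it is given by
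\begin{equation}\label{rho}
\sum_{i\ge1}\rho_\varphi(y_i(s))=\varphi(s)\,\tau\,(e^\zeta-1)\bigl(1+\lambda|_C\bigr).
\end{equation}
Since $\tau^2=\varepsilon^2=0$, the map $\rho_\varphi$ kills every $\mathcal P^{2i+1}$. On elements of odd degree it depends linearly on $\varphi$.

\begin{lemma}\label{interpolation}
Let $\xi\in\Ktop^1(K)$, and let $\Xi\in\mathcal R$ be an odd element that lifts the part of $\ch(\xi)$ of degree at most $2j+3$. Then
\[\rho_\varphi(\Xi)\in\tau\mathcal K\oplus\tau\varepsilon\mathcal K\qquad\text{for every }\varphi\in\Z w_0^\ast+\Z e_3^\ast.\]
\end{lemma}
\begin{proof}
Take $r\in\{j+1,j+2\}$, and a linear system $\PP^j$ of divisors of degree $r$ on $E$. The sum of such a divisor is constant. For this family,
\[G(a)=\Bigl(\int_Ea\Bigr)(1-e^\zeta)+r\,a_0\,e^\zeta,\]
where $a_0$ is the component of $a$ of degree zero.

For $0\le b\le j-1$, form a configuration $\nu_b:\Sigma\to K$ out of the following clusters: one copy of this family translated by $(0,0,t)$, the point $(0,0,-rt)$, a further $b$ copies of the family which do not depend on $t$, and the auxiliary family over $C$. All copies use the same parameter in $\PP^j$. The total length is at most $j(j+2)+4\le m$.

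Choose $\tau=-[dt]$ and put $\varphi_r=w_0^\ast-re_3^\ast$. Only the first two clusters contribute to the odd classes, and they give
\[\nu_b^\ast G(s)=\varphi_r(s)\,\tau\,(e^\zeta-1),\qquad s\in S.\]
For even $a$, the part of $\nu_b^\ast G(a)$ of positive degree is the contribution of $C$ plus
\[(1+b)\Bigl(ra_0-\int_Ea\Bigr)(e^\zeta-1).\]
These formulas make sense for any integer $b$. They define ring homomorphisms $\mathcal R\to H^\ast(\Sigma;\Q)$ that depend polynomially on $b$, and the value at $b=-1$ is $\rho_{\varphi_r}$.

Each occurrence of $b$ comes with a factor $\zeta$, and so does each odd generator. As $\zeta^{j+1}=0$, the image of $\Xi$ is a polynomial of degree at most $j-1$ in $b$. Its $j$-th finite difference vanishes, and $\dim_\R\Sigma=2j+3$, so
\[\rho_{\varphi_r}(\Xi)=\sum_{b=0}^{j-1}(-1)^b\binom{j}{b+1}\ch(\nu_b^\ast\xi).\]
The right hand side lies in $H^\ast(S^1\times C;\Z)\otimes\mathcal K$ by the K\"unneth formula. This proves the claim for $\varphi_{j+1}$ and $\varphi_{j+2}$, which generate $\Z w_0^\ast+\Z e_3^\ast$.
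\end{proof}

\begin{proof}[Proof of Proposition \ref{higher}]
Let $\xi$ be the class attached to $x$ by Proposition \ref{obstruction}. We have $2j+3<m$. By Proposition \ref{levelone}, we can choose the lift $\Xi$ so that, modulo the spaces $\mathcal P^{2i+1}$,
\[\Xi=\sum_{i=1}^{j+1}y_i(s_i)+\sum_{i=1}^{j}\bigl(c_i(s_i')+h\,y_i(s_i'')\bigr).\]
Put $a_i=w_0^\ast(s_i)$, so that $a_1=\theta(x)$, and define
\[F=\sum_{i=1}^ja_i\frac{\zeta^i}{i!},\qquad F_1=\sum_{i=1}^ja_{i+1}\frac{\zeta^i}{i!},\qquad F_2=\sum_{i=1}^jw_0^\ast(s_i')\frac{\zeta^i}{i!}.\]

For the auxiliary family (i) we have $\lambda|_C=\varepsilon/2m$. Formulas (\ref{defc}) and (\ref{rho}) give
\[\rho_{w_0^\ast}(\Xi)=\tau F+\tau\varepsilon\,\frac{F_1-F_2}{2m}.\]
For the family (ii) we have $\lambda|_C=0$. The class dual to $e_1e_2$ is $e_3e_4$, and $e_3^\ast(\iota_{e_3e_4}w)=w_0^\ast(w)$. So in this case the coefficient of $\tau\varepsilon$ in $\rho_{e_3^\ast}(\Xi)$ is $-F_2/m$. By Lemma \ref{interpolation}, the elements $F$, $(F_1-F_2)/2m$ and $F_2/m$ all lie in $\mathcal K$. Therefore
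\[F\in\mathcal K,\qquad F_1\in m\mathcal K.\]

Write $F=\sum_{i=1}^jf_iz^i$ with $f_i\in\Z$. Modulo $z^j$, we have
\[(1+z)\frac{dF}{dz}=\frac{dF}{d\zeta}=a_1+F_1.\]
Thus $dF/dz=a_1(1+z)^{-1}$ in $(\Z/m\Z)[z]/(z^j)$. The coefficient of $z^{j-1}$ gives
\[jf_j\equiv(-1)^{j-1}a_1\pmod m.\]
As $j$ divides $m$, it divides $a_1=\theta(x)$.
\end{proof}

\subsection{Proofs of the main results}\label{ss:conclusion}
\begin{proof}[Proof of Theorem \ref{intro:coniveau}]
The Abel-Jacobi map of $X$ is surjective by \cite{markman}, so by Lemma \ref{cylinder} the subgroup $\tilde N^1H^3(X;\Z)$ has finite index in $H^3(X;\Z)$. Theorem \ref{torsionfree} then gives $N^1H^3(X;\Z)=H^3(X;\Z)$. By Propositions \ref{two} and \ref{higher}, the surjection $\theta$ maps $\tilde N^1H^3(X;\Z)$ into $j\Z$. Its reduction modulo $j$ is the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:index}]
Suppose a cycle on $J\times X$ induces multiplication by $k$ on $J$. By Lemma \ref{cylinder}, the class $k\,x(w_0)$ lies in $\tilde N^1H^3(X;\Z)$ up to torsion. Since $\theta$ kills torsion and $\theta(x(w_0))=1$, Propositions \ref{two} and \ref{higher} show that every admissible $j$ divides $k$.
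\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:nouniv}]
Write $m=jk$, where $j$ is the least prime factor of $m$. If $j=2$, then the hypothesis gives $m\ge6$. If $j$ is odd, then $k$ is odd and at least $j$. The hypothesis excludes $k=j$. It also excludes $k=j+2$, since in that case $k$ has no prime factor below $j$ and so is prime. Hence $m\ge j(j+4)\ge j^2+2j+4$.

In both cases $j$ is admissible, so $X$ has no universal cycle. Finally, the identification $H_1(J;\Z)=H^3(X;\Z)/\mathrm{tors}$ lifts to an integral Hodge class in $H^1(J;\Z)\otimes H^3(X;\Z)\subset H^4(J\times X;\Z)$. A cycle with this class would be universal, so the class is not algebraic.
\end{proof}

\end{document}
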